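\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ngo}{\mathfrak n}\newcommand{\vg}{\mathfrak v}
\newcommand{\yg}{\mathfrak y}\newcommand{\zg}{\mathfrak z}
\newcommand{\nca}{\mathcal N}\newcommand{\tca}{\mathcal T}
\newcommand{\hca}{\mathcal H}
\newcommand{\Gl}{\mathrm{GL}}\newcommand{\Sl}{\mathrm{SL}}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Almost all nilpotent Lie algebras are Einstein nilradicals]{Almost all nilpotent Lie algebras are two-step Einstein nilradicals}
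\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lauret asked whether a nilpotent Lie algebra is an Einstein nilradical with probability one. Generic two-step algebras of almost every type are known to be so, but the variety of nilpotent Lie algebras has many other components. We compute the dimension of this variety exactly for all large $n$ and show that the algebras of step at least three have codimension at least $n^2/5$. Hence almost every nilpotent Lie algebra is a two-step Einstein nilradical. The same argument shows that almost all groups of order $p^n$ have class two. It gives an asymptotic formula for their number, and in particular the error term $O(n^2)$ conjectured by Sims.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

An {\it Einstein nilradical} is a real nilpotent Lie algebra $\ngo$ which occurs as the nilradical of an Einstein solvmanifold. By \cite{soliton}, this amounts to the existence of a {\it nilsoliton}, an inner product on $\ngo$ whose Ricci operator satisfies
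\begin{equation}\label{nilsol}
\Ric=cI+D,\qquad c\in\RR,\quad D\in\Der(\ngo).
\end{equation}

Both existence and non-existence occur in large families. A generic two-step algebra of almost any given type is an Einstein nilradical \cite{Ebr,Nkl}. On the other hand, Will \cite{Wll} found curves of two-step algebras which are not, and Jablonski \cite{Jbl} found families with arbitrarily many parameters. The variety $\nca_n$ of nilpotent Lie brackets in dimension $n$ even has components whose generic member has only nilpotent derivations \cite{Khk}, which excludes \eqref{nilsol}. Among the open problems in \cite{survey}, Lauret asks whether one of the two behaviours has probability one in some sense.

To answer this for the natural measure on $\nca_n$, one has to know which components are the largest. Neretin \cite{Nrt} proved that $\dim\nca_n=\frac2{27}n^3+O(n^{8/3})$, but this error is too big to compare the two-step components with the others. The same difficulty is well known for the number $f(p,n)$ of groups of order $p^n$. Higman \cite{Hgm} and Sims \cite{Sms} proved that $\log_pf(p,n)=\frac2{27}n^3+O(n^{8/3})$. The best error term known to us is $O(n^{5/2})$, due to Newman and Seeley (see \cite{BNV}). Sims conjectured that it is $O(n^2)$, and it has long been expected that almost all these groups have class two.

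We settle these questions for all $n$ larger than an absolute constant, which we do not compute. We prove that
$$
\dim\nca_n=\tfrac12\,r(r+1)(n-r),\qquad r=\lfloor 2n/3\rfloor,
$$
and that the brackets of step at least three have codimension at least $n^2/5$ (Theorem \ref{dimension}). It follows that, off a subvariety of smaller dimension, every real nilpotent Lie algebra is a two-step Einstein nilradical (Theorem \ref{einstein}). For groups, we prove that the proportion with class at least three is at most $p^{-n^2/5}$ and that, for an absolute constant $c>0$,
$$
f(p,n)=\big(1+O(p^{-cn^2})\big)\sum_{r+z=n}\frac{p^{\,zr(r+1)/2}}{|\Gl_r(\FF_p)|\,|\Gl_z(\FF_p)|}
$$
(Theorem \ref{groups}). Thus $\log_pf(p,n)=\frac2{27}n^3-\frac49n^2+O(n)$. We also obtain that almost every group of order $p^n$ has a $p$-group as its automorphism group. This was asked by Mann \cite{Mnn}; Helleloid and Martin \cite{HM} proved versions in which the groups are ordered by number of generators and $p$-class.

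Our count can be compared with the construction in \cite{Wll}. There, new algebras are made by adding to a two-step algebra some brackets which a diagonal one-parameter group removes again, and they are then controlled through this degeneration and its closed orbit. Every nilpotent Lie algebra arises from a two-step one by adding brackets in this way. We show that the Jacobi identity leaves too few ways of doing so to compete with the two-step algebras. The invariant $s$ below and the division of generators into blocks come from \cite{Sms}, and the count of groups of class two goes back to \cite{Hgm}.

\section{Preliminaries}\label{pre}

We regard $\nca_n$ as an algebraic subset of $\Lambda^2(\CC^n)^*\otimes\CC^n$, on which $\Gl_n$ acts by change of basis. Real two-step algebras with $r$ generators and derived algebra of dimension $z$ are given by the real surjective elements of $W=\Lambda^2(\CC^r)^*\otimes\CC^z$. Let $S=\Sl_r(\CC)\times\Sl_z(\CC)$.

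\begin{theorem}\label{git}
\
\begin{itemize}
\item[(i)] \cite{Ppv} If a generic point of $W$ has finite stabilizer in $S$, then the points of a nonempty Zariski open subset of $W$ have closed $S$-orbits.
\item[(ii)] \cite[Proposition 9.1]{degeneration} A real surjective $\mu\in W$ with closed $S$-orbit defines an Einstein nilradical.
\end{itemize}
\end{theorem}

In (ii) the real orbit is closed as well \cite{BHC}, so it has a point of minimal norm. There $\Ric$ is scalar on $\RR^r$ and on $\RR^z$, which gives \eqref{nilsol}.

The following degeneration explains the plan of the proof. Given a nilpotent Lie algebra $(\ngo,\mu)$, let $\zg$ be the intersection of its centre with $[\ngo,\ngo]$, and choose decompositions
$$
\ngo=\vg\oplus\yg\oplus\zg,\qquad[\ngo,\ngo]=\yg\oplus\zg.
$$
Write $r,d,z$ for the dimensions of $\vg,\yg,\zg$. Then $d=0$ exactly when $\ngo$ is at most two-step. If $\phi_t$ acts on the three summands by $e^t,e^{3t/2},e^{2t}$, then $\phi_t.\mu$ converges, as $t\to\infty$, to the component $\vg\times\vg\to\zg$ of $\mu$. This bracket lives in dimension $n-d$, and for small $d$ the drop in dimension costs about $\frac29dn^2$ parameters. Section \ref{close} shows that the brackets removed by $\phi_t$ give back only $O(d^2n)$. Section \ref{far} deals with large $d$.

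We carry out the count for finite $p$-groups, which covers Lie algebras too. Throughout, $n$ is large, and neither its lower bound nor any implied constant depends on $p$. Groups are counted up to isomorphism.

For a finite $p$-group $G$ we write $\dim G=\log_p|G|$. Its Frattini subgroup $\Phi=\Phi(G)$ is generated by the commutators $[x,y]=x^{-1}y^{-1}xy$ and the $p$-th powers. Every generating set contains one with $r(G)=\dim G/\Phi$ elements. Put
$$
Z_G=\{y\in\Phi:\ y\text{ is central in }G,\ y^p=1\}.
$$
The {\it type} of $G$ is $(r,z,d)$, where $r=r(G)$, $z=\dim Z_G$ and $d=\dim\Phi/Z_G$. If $d=0$, then $G$ has class at most two.

Let $s(G)$ be the least number of generators of a subgroup $K$ with $\Phi(K)=\Phi$. If $H\le G$ and $\Phi(H)\ne\Phi$, then some commutator or $p$-th power lies outside $\Phi(H)$. So adjoining two elements to $H$ enlarges $\Phi(H)$, and
\begin{equation}\label{sbound}
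s(G)\le2\dim\Phi.
\end{equation}

We will often use the following fact.
\begin{itemize}
\item[(E)] If $N$ has index $p$ in the $p$-group $\langle N,x\rangle$, then this group is determined by $N$, by $x^p\in N$, and by the elements $[y,x]\in N$ for $y$ in a generating set of $N$.
\end{itemize}
All cohomology has coefficients in $\FF_p$ unless others are shown, and $h(G)=\dim H^2(G)$.

\begin{lemma}\label{basic}
\
\begin{itemize}
\item[(i)] There are at most $p^{2(s+1)k^2}$ pairs consisting of a group of order $p^k$ and a generating $s$-tuple.
\item[(ii)] If $r=r(G)$ and $\ell=\dim\Phi$, then $h(G)\le\frac12r(r+1)+9\ell^2$.
\end{itemize}
\end{lemma}

\begin{proof}
For $N$ normal in $G$, the Hochschild--Serre spectral sequence gives
$$
h(G)\le h(G/N)+\dim H^1(G/N,H^1(N))+h(N).
$$
Taking $N$ central of order $p$, we get by induction $h(G)\le(r(G)+1)\dim G$. A group as in (i) is built by $k$ central extensions, each chosen in at most $p^{(s+1)k}$ ways, and it has at most $p^{sk}$ tuples. This proves (i).

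Taking $N$ of index $p$ gives $h(G)\le h(N)+r(N)+1$. Let $K$ have $s=s(G)$ generators and $\Phi(K)=\Phi$. Every group between $K$ and $G$ has Frattini subgroup $\Phi$. Going up from $K$ to $G$, we find $h(G)\le(s+1)(s+\ell)+\sum_{j=s}^{r-1}(j+1)$, and (ii) follows from \eqref{sbound}.
\end{proof}

Two classical results take us back to Lie algebras. By the Lazard correspondence \cite{Lzr}, for $p>n$ the Campbell--Hausdorff formula turns a nilpotent Lie algebra of dimension $n$ over $\FF_p$ into a group of order $p^n$ and exponent $p$. This is injective on isomorphism classes and preserves $(r,z,d)$.

By the Lang--Weil estimate \cite{LW}, if $X$ is a locally closed subscheme of an affine space over $\ZZ$ and $\dim X(\CC)=\Delta$, then
\begin{equation}\label{lw}
|X(\FF_p)|\ge\tfrac12p^{\Delta}\quad\text{for infinitely many primes }p.
\end{equation}
One takes large primes which split completely in a number field over which a component of dimension $\Delta$ is defined.

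\section{Groups far from class two}\label{far}

In this section we discard every type except those with $r$ near $2n/3$ and $d$ small. Recall that $\frac12x(1-x)^2\le\frac2{27}$ on $[0,1]$, with equality only at $x=\frac13$.

\begin{lemma}\label{larges}
For each $\delta>0$ there is $c>0$ such that, for large $n$, at most $p^{(2/27-c)n^3}$ groups of order $p^n$ have $s(G)>\delta n$.
\end{lemma}

\begin{proof}
We may assume $\delta\le1/100$. Those with $r(G)\le n/30$ number at most $p^{n^3/15+2n^2}$ by Lemma \ref{basic}(i), and $\frac1{15}<\frac2{27}$. So let $r(G)>n/30$. Fix $0<\varepsilon<\delta/9$, to be chosen small, and put $m=\lceil\varepsilon^2n\rceil$ and $e=\lfloor\delta n/3\rfloor$.

Let $\kappa(t)$ be the largest dimension of a subgroup of $G$ generated by $t$ elements. Since $0\le\kappa\le n$, one of the numbers $t=0,2m,\dots,2m\lfloor1/\varepsilon\rfloor$ satisfies
\begin{equation}\label{slow}
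\kappa(t+2m)\le\kappa(t)+\varepsilon n.
\end{equation}
Note that $t\le3\varepsilon n$. Choose a subgroup $K$ with a generating $t$-tuple and of dimension $k=\kappa(t)$. Then $\dim\Phi(K)\ge k-t$.

As $t+2e\le\delta n<s(G)$, we can enlarge the Frattini subgroup $e$ times by adjoining two elements each time. This gives $H\ge K$ with at most $\delta n$ generators and $\dim\Phi(H)\ge k-t+e$. Moreover $n-\dim H\ge r(G)-\delta n\ge n/50$.

Take a chain $K=N_0<N_1<\dots<N_{n-k}=G$ through $H$, with all indices equal to $p$, and elements $x_j\in N_j\smallsetminus N_{j-1}$. Since $r(N_j)=k+j-\dim\Phi(N_j)$, we have $r(N_j)\le j+t$ for all $j$, and $r(N_j)\le j+t-e$ once $N_j\ge H$. These upper bounds depend only on $t$, $k$ and $\dim H$. Their sum over $0\le j<n-k$ is at most
\begin{equation}\label{pairs}
\tfrac12(n-k)^2+tn-en/50.
\end{equation}

Divide the $x_j$ into at most $\varepsilon^{-2}+1$ consecutive blocks $B_a$ of size at most $m$, and let $H_{ab}=\langle K,B_a,B_b\rangle$. By \eqref{slow}, $\dim H_{ab}\le k+\varepsilon n$.

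We now rebuild, by induction on $j$, the group $N_j$ together with its listed generators and its subgroups $H_{ab}\cap N_j$. For $j=0$ these subgroups all equal $K$, and there are at most $p^{2(t+1)n^2}$ choices.

Suppose the data are known for $j-1$. Select $r(N_{j-1})$ of the listed generators which generate $N_{j-1}$, by some fixed rule. For each selected $y$, the commutator $[y,x_j]$ lies in a known subgroup $H_{ab}\cap N_{j-1}$, so it has at most $p^{k+\varepsilon n}$ values. There are at most $p^n$ values for $x_j^p$, and by (E) we then know $N_j$. Each $H_{ab}\cap N_j$ is generated by $H_{ab}\cap N_{j-1}$ and one more element, which has at most $p^n$ values.

By \eqref{pairs}, the logarithm in base $p$ of the total number of choices is at most
\begin{multline*}
2(t+1)n^2+(k+\varepsilon n)\big(\tfrac12(n-k)^2+tn-en/50\big)+O(\varepsilon^{-4}n^2)\\
\le\tfrac12k(n-k)^2-ken/50+O(\varepsilon n^3).
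\end{multline*}
The first two terms on the right add up to at most $n^3/20$ if $k\le n/10$, and to at most $\frac2{27}n^3-en^2/500$ otherwise. Taking $\varepsilon$ small in terms of $\delta$ and summing over $t$, $k$ and $\dim H$ concludes the proof.
\end{proof}

Let $G$ have type $(r,z,d)$, and put $s=s(G)$ and $t=\min\{r,s+d\}$. We call a generating tuple $x_1,\dots,x_r$ {\it adapted} if $K=\langle x_1,\dots,x_s\rangle$ and $N=\langle x_1,\dots,x_t\rangle$ satisfy
$$
\Phi(K)=\Phi,\qquad C_\Phi(N)=C_\Phi(G),
$$
where $C_\Phi$ denotes the centralizer in $\Phi$. Such tuples exist. Indeed, starting from $K$, we can adjoin elements which shrink the centralizer until it equals $C_\Phi(G)$, and this takes at most $d$ steps. Being adapted depends only on the images of $x_1,\dots,x_t$ in $G/\Phi$.

The next lemma is the group form of the identity $[[x,x'],u]=[[x,u],x']+[x,[x',u]]$. It says that most brackets are forced, up to a central term, by a few of them.

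\begin{lemma}\label{forced}
For an adapted tuple, consider the following data: the group $K$ with its tuple, and the elements of $\Phi(K)$
$$
x_j^p\quad(j>s),\qquad[x_i,x_j]\quad(j>s,\ i<j,\ i\le t).
$$
They determine the subgroup $Z_G\le K$ and the cosets $[x_i,x_j]Z_G$ for $t<i<j$. In particular, they determine $G/Z_G$ with its tuple.
\end{lemma}

\begin{proof}
By (E) the data determine $N$. Hence they determine $C_\Phi(N)=C_\Phi(G)$ and $Z_G$. For $j>t$ they also determine the automorphism $\theta_j(u)=x_j^{-1}ux_j$ of $N$, which is normal because it contains $\Phi$.

Let $y=[x_i,x_j]\in\Phi$ with $t<i<j$. The automorphism of $N$ induced by $y$ is determined by $\theta_i$ and $\theta_j$. So any other value of $y$ occurring with the same data has the form $yw$ with $w\in C_\Phi(N)$. Raising $x_j^{-1}x_ix_j=x_iy$ to the $p$-th power gives
$$
\theta_j(x_i^p)=x_i^p\,\theta_i^{p-1}(y)\cdots\theta_i(y)\,y.
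$$
The same equation holds for $yw$. Since $w$ is central in $N$ and fixed by $\theta_i$, we obtain $w^p=1$, that is, $w\in Z_G$. The last assertion follows from (E).
\end{proof}

For $0<\eta\le1/100$, we say that a type $(r,z,d)$ with $r+z+d=n$ is {\it $\eta$-close} if $|r-2n/3|\le\eta n$ and $d\le\eta n$. In that case $r,z\ge n/4$.

\begin{proposition}\label{farprop}
For each $\eta$ there is $c>0$ such that, for large $n$, at most $p^{(2/27-c)n^3}$ groups of order $p^n$ have a type which is not $\eta$-close.
\end{proposition}

\begin{proof}
By Lemma \ref{larges} we may assume $s\le\delta n$, with $\delta\le1/100$ as small as we wish. Fix the type and $s$, and let $\ell=n-r$. Each element listed in Lemma \ref{forced} has at most $p^\ell$ values. Once they are chosen, each of the $\binom{r-t}2$ remaining commutators has at most $p^{\ell-d}$ values. By (E) and Lemma \ref{basic}(i), the logarithm of the number of groups is at most
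$$
2(s+1)n^2+r\ell+\tbinom r2\ell-\tbinom{r-t}2d\le\tfrac12r^2(n-r)-\tbinom{r-t}2d+2\delta n^3+O(n^2).
$$
If $|r-2n/3|>\eta n$, the first term on the right is at most $(\frac2{27}-c')n^3$ for some $c'=c'(\eta)>0$. Otherwise $d>\eta n$ and $r-t\ge r-s-\ell\ge n/4$, so $\binom{r-t}2d\ge\eta n^3/40$. It remains to choose $\delta$ small and to sum over the types and $s$.
\end{proof}

\section{Groups close to class two}\label{close}

We now view $G$ as a central extension of $Q=G/Z_G$. The first step is that very few groups $Q$ can appear.

\begin{lemma}\label{fewQ}
Fix a type $(r,z,d)$ with $d\ge1$ and $r+z+d=n$. There are at most $p^{O(d^2n)}$ pairs consisting of a group $Q=G/Z_G$, with $G$ of this type, and a basis of $Q/\Phi(Q)$.
\end{lemma}

\begin{proof}
We first make $Z_G$ small without changing $Q$. Let $Y\le\Phi$ be the preimage of $Z_Q$. For $y\in Y$, the map $x\mapsto[y,x]$ is a homomorphism $G\to Z_G$, so it vanishes on $\Phi$. Thus $Y$ is abelian. If $x_1,\dots,x_r$ generate $G$, then
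$$
Y\longrightarrow(Z_G)^{r+1},\qquad y\mapsto(y^p,[y,x_1],\dots,[y,x_r]),
$$
is a homomorphism with kernel $Z_G$. Since $\dim Y/Z_G\le d$, there are at most $d$ linear functionals on $Z_G$ which, applied to each coordinate, keep the kernel equal to $Z_G$. Let $Z_1$ be their common kernel and $G_1=G/Z_1$.

An element of $Z_{G_1}$ maps into $Z_Q$, so it lies in $Y/Z_1$. By the choice of $Z_1$ it then lies in $Z_G/Z_1$. Therefore $Z_{G_1}=Z_G/Z_1$ and $G_1/Z_{G_1}=Q$. The type of $G_1$ is $(r,z_1,d)$ with $z_1\le d$.

For $G_1$ we have $\dim\Phi\le2d$. Hence $s\le4d$ by \eqref{sbound}, $t\le5d$ and $\dim K\le6d$. Record the coordinates, in the given basis, of the first $t$ members of an adapted tuple of $G_1$; there are at most $p^{tr}$ possibilities. Complete these vectors to a basis by a fixed rule and lift it to an adapted tuple. The pair to be counted is determined by the recorded coordinates and the data of Lemma \ref{forced}. These data take at most $p^{O(d^3)}p^{2d(t+1)r}$ values. Summing over $s$ and $z_1$ gives the bound.
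\end{proof}

Since we count isomorphism classes, we also need changes of basis to act almost freely. For a linear operator $g$ over a field $F$, put
$$
\rho(g)=\min_{\lambda\in\overline F}\rank(g-\lambda).
$$
If $\rho(g)<r/2$ for $g\in\Gl_r(\FF_p)$, the minimizing $\lambda$ is unique and so lies in $\FF_p$. It follows that at most $p^{1+2er}$ elements of $\Gl_r(\FF_p)$ have $\rho\le e$. Similarly, the set $\{\rho\le e\}$ has dimension at most $1+2er$ in $\Gl_r(\CC)$.

\begin{lemma}\label{fixed}
Let $n/4\le r,z\le n$, $d\le n/100$, $g\in\Gl_r(F)$ and $g'\in\Gl_z(F)$. Let $\alpha$ be an invertible operator on a space $\hca$ with
$$
\dim\hca\ge\tbinom r2-d,\qquad\rho(\alpha)\ge\rho(\Lambda^2g)-d.
$$
Then, for large $n$, the fixed space of $\alpha\otimes g'$ in $\hca\otimes F^z$ has codimension at least $\max\{\rho(g),\rho(g')\}\,n^2/256$.
\end{lemma}

\begin{proof}
We may assume that $F$ is algebraically closed. Putting $g'$ or $\alpha$ in triangular form shows that $\rank(\alpha\otimes g'-1)$ is at least $z\rho(\alpha)$ and at least $\rho(g')\dim\hca$. It therefore suffices to prove $\rho(\alpha)\ge\rho(g)r/16$ when $\rho(g)\ge1$.

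Take a maximal family $v_1,\dots,v_j$ such that $v_1,gv_1,\dots,v_j,gv_j$ are independent, and let $U$ be the span of these $2j$ vectors. On a complement of $U$, each vector is an eigenvector of $g$ modulo $U$. So some $g-\lambda$ maps this complement into $U$, and $\rho(g)\le4j$.

Keep $k=\lceil\rho(g)/4\rceil$ of the $v_i$, and choose $w_1,\dots,w_{r-2k}$ so that the $v_i$, $gv_i$ and $gw_l$ form a basis. Modulo the $v_i$, the operator $\Lambda^2g-\lambda$ sends the elements $v_i\wedge w_l$ to the independent elements $gv_i\wedge gw_l$. As $k\le(r+2)/4$, we get
$$
\rho(\alpha)\ge k(r-2k)-d\ge k(r/2-1)-d\ge kr/4.\qedhere
$$
\end{proof}

Over $\FF_p$, the sum of $p^{-\max\{\rho(g),\rho(g')\}n^2/256}$ over all pairs $(g,g')$ which are not both scalar is thus at most
\begin{equation}\label{sum}
\sum_{e\ge1}p^{2+4en-en^2/256}\le p^{-n^2/300}.
\end{equation}

Let $f_1(r,z,d)$ be the number of groups of type $(r,z,d)$. For odd $p$, let $f_0(r,z,d)$ be the number of those of exponent $p$. For $\iota=0,1$ put
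$$
m_\iota=\tbinom r2+\iota r,\qquad E_\iota(r,\ell)=\ell m_\iota-r^2-\ell^2.
$$

\begin{proposition}\label{closeprop}
There is an absolute constant $\eta$ such that, for large $n$ and every $\eta$-close type with $d\ge1$,
$$
\log_pf_\iota(r,z,d)\le E_\iota(r,n-r)-0.21\,dn^2,\qquad\iota=0,1.
$$
\end{proposition}

\begin{proof}
Fix $Q=G/Z_G$ and let $V=Q/\Phi(Q)$. Note that $\dim\Phi(Q)=d$. If $\iota=1$, let $\hca=H^2(Q)$. If $\iota=0$, let $\hca\subset H^2(Q)$ consist of the classes which vanish on every subgroup of order $p$. In both cases $G$ is given by an element of $X=\hca\otimes\FF_p^z$, and elements in the same orbit of $\Aut(Q)\times\Gl_z(\FF_p)$ give isomorphic groups.

When $\iota=0$, the group $Q$ has exponent $p$, so the Bockstein of a nonzero element of $H^1(Q)$ is never in $\hca$. Thus $\hca$ has codimension at least $r$ in $H^2(Q)$. By Lemma \ref{basic}(ii), in both cases
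$$
\dim\hca\le m_\iota+9d^2.
$$

The module $H^2(V)$ is $\Lambda^2V^*\oplus V^*$ for odd $p$ and $S^2V^*$ for $p=2$, so it has $\Lambda^2V^*$ as a quotient. The space $\hca$ contains the inflation of $H^2(V)$ if $\iota=1$, and that of $\Lambda^2V^*$ if $\iota=0$. By the five-term exact sequence, inflation has a kernel of dimension at most $d$. Hence Lemma \ref{fixed} applies to each automorphism of $Q$, with $\alpha$ its action on $\hca$ and $g$ its action on $V^*$.

Let $A_Q$ be the image of $\Aut(Q)$ in $\Gl(V)$. There are fewer than $p^2$ scalar pairs $(g,g')$. By Burnside's lemma and \eqref{sum}, the number of orbits on $X$ is at most
$$
\frac{(p^2+1)\,|X|}{|A_Q|\,|\Gl_z(\FF_p)|}.
$$
Now $\sum_Q|\Gl_r(\FF_p)|/|A_Q|$ is the number of pairs counted in Lemma \ref{fewQ}, and $|\Gl_k(\FF_p)|\ge p^{k^2-2}$. So, for an absolute constant $C$,
$$
\log_pf_\iota(r,z,d)\le E_\iota(r,z)+Cd^2n\le E_\iota(r,z+d)-d(m_\iota-2n-Cdn).
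$$
For an $\eta$-close type and large $n$ we have $m_\iota\ge0.214\,n^2$. It suffices to take $\eta\le1/100$ with $C\eta\le0.003$.
\end{proof}

From now on $\eta$ is this constant.

\section{The generic nilpotent Lie algebra}

Let $\tca_r\subset\nca_n$ be the set of brackets whose derived algebra is central and has dimension $z=n-r$. It is an open subset of the vector bundle over the Grassmannian of $z$-planes $\zg\subset\CC^n$ with fibre $\Hom(\Lambda^2(\CC^n/\zg),\zg)$. When nonempty, it is therefore irreducible of dimension
$$
T(r)=rz+z\tbinom r2=\tfrac12r(r+1)(n-r).
$$
Since $T(r+1)-T(r)=\frac12(r+1)(2n-3r-2)$, the maximum $T_n$ of $T$ is attained at $r=\lfloor2n/3\rfloor$. It is attained also at $r=\lfloor2n/3\rfloor+1$ when $n\equiv1\pmod3$, and nowhere else.

\begin{theorem}\label{dimension}
For large $n$, the brackets of step at least three form a subset of $\nca_n$ of dimension at most $T_n-n^2/5$. Consequently $\dim\nca_n=T_n$, and the components of this dimension are the closures of the one or two sets $\tca_r$ with $T(r)=T_n$.
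\end{theorem}

\begin{proof}
These brackets are the points of a locally closed scheme $X$ over $\ZZ$. Let $p>n$. A Lie algebra over $\FF_p$ of type $(r,z,d)$ has the $p^{rz}$ automorphisms $1+\psi$, with $\psi\in\Hom(\ngo/[\ngo,\ngo],\zg)$. So its isomorphism class contains at most $p^{n^2-rz}$ brackets.

By the Lazard correspondence and Proposition \ref{farprop}, the types which are not $\eta$-close contribute at most $p^{(2/27-c)n^3+n^2}$ points to $X(\FF_p)$. For an $\eta$-close type we have $d\ge1$. By Proposition \ref{closeprop}, the logarithm of its contribution is at most
$$
E_0(r,n-r)+n^2-rz-0.21\,dn^2=T(r)+rd-0.21\,dn^2\le T_n-0.205\,n^2.
$$
There are at most $n^2$ such types, and $T_n\ge\frac2{27}n^3$. Hence $|X(\FF_p)|\le p^{T_n-n^2/5}$ for all $p>n$, and \eqref{lw} gives the bound on the dimension. The rest of $\nca_n$ is the union of the sets $\tca_r$.
\end{proof}

We can now answer Lauret's question. That the generic member of these $\tca_r$ is an Einstein nilradical is known \cite{Ebr,Nkl}; we include the argument because it is immediate from Lemma \ref{fixed}.

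\begin{theorem}\label{einstein}
For large $n$, there is an algebraic subset of $\nca_n$ of dimension less than $\dim\nca_n$ outside which every real bracket is a two-step Einstein nilradical. Thus, for the Hausdorff measure of top dimension on the real points of $\nca_n$, almost every nilpotent Lie algebra is an Einstein nilradical.
\end{theorem}

\begin{proof}
By Theorem \ref{dimension}, we only need to consider $\tca_r$ with $T(r)=T_n$. Apply Lemma \ref{fixed} over $\CC$ with $d=0$. For $e\ge1$, the points of $W$ fixed by some pair $(g,g')$ with $\max\{\rho(g),\rho(g')\}=e$ form a set of dimension at most
$$
\dim W+2+4en-en^2/256<\dim W.
$$
So the stabilizer in $S$ of a generic point consists of scalar pairs, and is finite.

By Theorem \ref{git}(i), the Zariski closure of the union of the non-closed $S$-orbits is a proper subset of $W$. It is invariant under $\Gl_r\times\Gl_z$, so it defines a subset of $\tca_r$ of smaller dimension. Every real bracket of $\tca_r$ outside this subset is an Einstein nilradical by Theorem \ref{git}(ii). Finally, the real points of $\tca_r$ form a manifold of dimension $T_n$, whereas those of a smaller-dimensional algebraic set have $T_n$-dimensional measure zero.
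\end{proof}

\begin{remark}
Two-step algebras are $\mathbb N$-graded. The conclusion therefore also holds within the class of $\mathbb N$-graded nilpotent Lie algebras, where the obvious obstruction to \eqref{nilsol} is absent.
\end{remark}

\section{The number of $p$-groups}

The case $\iota=1$ of the preceding estimates gives the corresponding result for groups.

\begin{theorem}\label{groups}
There are absolute constants $c>0$ and $n_0$ such that the following hold for every prime $p$ and every $n\ge n_0$.
\begin{itemize}
\item[(i)] Among the groups of order $p^n$, the proportion whose Frattini subgroup is not central and elementary abelian is at most $p^{-n^2/5}$.
\item[(ii)] The number of groups of order $p^n$ is
$$
f(p,n)=\big(1+O(p^{-cn^2})\big)\sum_{r+z=n}\frac{p^{\,zr(r+1)/2}}{|\Gl_r(\FF_p)|\,|\Gl_z(\FF_p)|}.
$$
In particular, $\log_pf(p,n)=\frac2{27}n^3-\frac49n^2+O(n)$.
\item[(iii)] The proportion for which $\Aut(G)$ is not a $p$-group is $O(p^{-cn^2})$.
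\end{itemize}
\end{theorem}

\begin{proof}
Let $(r,z,0)$ be $\eta$-close and $V=\FF_p^r$. Put $X=H^2(V)\otimes\FF_p^z$ and $\Gamma=\Gl_r(\FF_p)\times\Gl_z(\FF_p)$. Then $|X|/|\Gamma|$ is the term indexed by $(r,z)$ in (ii).

The extension of $V$ defined by $\xi\in X$ has Frattini subgroup $\FF_p^z$ exactly when $\xi$ is injective as a map $(\FF_p^z)^*\to H^2(V)$. So the groups of type $(r,z,0)$ correspond to the $\Gamma$-orbits of injective elements. The proportion of non-injective elements is at most $p^{z-m_1}$.

A scalar pair $(\lambda,\lambda')\ne(1,1)$ exists only for odd $p$. It acts on $\Lambda^2V^*\otimes\FF_p^z$ and $V^*\otimes\FF_p^z$ by $\lambda^{-2}\lambda'$ and $\lambda^{-1}\lambda'$, so its fixed space has codimension at least $rz$. Together with Lemma \ref{fixed} and \eqref{sum}, this gives
$$
\sum_{\gamma\in\Gamma\smallsetminus\{1\}}|X^\gamma|=O(p^{-cn^2})\,|X|.
$$
By Burnside's lemma there are $(1+O(p^{-cn^2}))|X|/|\Gamma|$ orbits. The same estimate shows that at least $(1-O(p^{-cn^2}))|X|/|\Gamma|$ of them are free orbits of injective elements. For such an orbit, $\Aut(G)$ acts trivially on $G/\Phi$ and is therefore a $p$-group.

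Let $E=\max_rE_1(r,n-r)$. Substituting $r=2n/3+x$ shows that the maximum is attained with $x=O(1)$ and that $E=\frac2{27}n^3-\frac49n^2+O(n)$. The term of the sum in (ii) indexed by $(r,z)$ lies between $p^{E_1(r,z)}$ and $p^{E_1(r,z)+4}$. Hence $f(p,n)\ge\frac12p^E$.

The groups whose type is not $\eta$-close number at most $p^{(2/27-c')n^3}$ for some $c'>0$, by Proposition \ref{farprop}. A bound of the same form holds for the terms of the sum with $|r-2n/3|>\eta n$. By Proposition \ref{closeprop}, the groups of $\eta$-close type with $d\ge1$ number at most $n^2p^{E-0.21n^2}$. All three assertions follow.
\end{proof}

\begin{remark}
Although our proof requires $n$ to be large, the formula is already close for order $2^{10}$. The sum in (ii) is then about $4.87\cdot10^{10}$, and the number of groups is about $4.95\cdot10^{10}$ \cite{BEO}.
\end{remark}

\end{document}
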